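\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb}

\newcommand{\ddbar}{\sqrt{-1} \partial \overline{\partial}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\ti}[1]{\widetilde{#1}}
\newcommand{\de}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{A splitting theorem for nonpositive holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact K\"ahler manifold which carries a Hermitian metric of nonpositive holomorphic sectional curvature is finitely covered, isometrically, by a flat torus bundle over a manifold with ample canonical bundle. In particular its canonical bundle is semiample, and a conjecture of Heier-Lu-Wong-Zheng follows. The proof makes no use of abundance. We also construct a complete Hermitian threefold of negative holomorphic sectional curvature whose canonical bundle has negative degree on a compact curve.
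\end{abstract}
\maketitle

\section{Introduction}
Nonpositive holomorphic sectional curvature is a condition which passes to products and to complex submanifolds, and which is satisfied both by flat tori and by many manifolds with ample canonical bundle. In this paper we show that on compact K\"ahler manifolds every example is assembled from these two kinds. All manifolds are connected, and the curvature of a Hermitian metric is that of its Chern connection.

Building on the work of Wu-Yau \cite{WY}, Tosatti-Yang \cite{TY} proved that a K\"ahler metric of nonpositive holomorphic sectional curvature on a compact manifold $X$ forces $K_X$ to be nef. Tang \cite{Ta} recently observed that, thanks to theorems of Ou \cite{Ou} and Cao-H\"oring \cite{CH}, the metric may be taken to be Hermitian as long as $X$ is a K\"ahler manifold. In the same generality Wan \cite{Wa} showed that $K_X$ is ample if moreover the curvature is negative at one point, and Qin-Tian \cite{QT} showed that the metric is K\"ahler and flat if the curvature vanishes identically.

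Our aim is to describe the manifold and the metric in all the cases which lie between these two extremes:

\begin{theorem}\label{main}
Let $X$ be a compact K\"ahler manifold, and let $h$ be a Hermitian metric on $X$ with nonpositive holomorphic sectional curvature. Then there are a flat complex torus $T$, a projective manifold $Y$ with $K_Y$ ample, a Hermitian metric on $Y$ with nonpositive holomorphic sectional curvature, and a homomorphism $\pi_1(Y)\to T$, such that a finite \'etale cover of $(X,h)$ is holomorphically isometric to
$$(T\times\ti{Y})/\pi_1(Y).$$
In particular $K_X$ is semiample, and $\kappa(X)=\dim Y$.
\end{theorem}

Here $\ti{Y}$ is the universal cover of $Y$, and $\pi_1(Y)$ acts on $T$ by translations. Either factor may be a point. Conversely, every such quotient has nonpositive holomorphic sectional curvature.

Let $Q_{i\ov{j}k\ov{\ell}}$ be the curvature tensor of $h$, symmetrized in $i,k$ and in $j,\ell$. This is the part of the curvature which is determined by the holomorphic sectional curvature. Following \cite{HLWZ}, we call
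$$N_x=\{v\in T^{1,0}_xX\ :\ Q(v,\cdot,\cdot,\cdot)=0\}$$
the space of truly flat vectors at $x$. As a first consequence we obtain the conjecture stated by Heier-Lu-Wong-Zheng in the introduction of \cite{HLWZ}:

\begin{corollary}\label{cor}
If a compact manifold $X$ has a K\"ahler metric with nonpositive holomorphic sectional curvature, then $\kappa(X)=\max_{x\in X}\mathrm{codim}\,N_x$.
\end{corollary}

Indeed, call this maximum $r$. The vectors tangent to $T$ are truly flat, so $r\leq\kappa(X)$. On the other hand, for a K\"ahler metric $N_x$ lies in the kernel of the Ricci form, so that $c_1(X)^{r+1}=0$ and $\kappa(X)\leq r$.

We also get criteria for ampleness in which the curvature is allowed to vanish in some direction at every point:

\begin{corollary}\label{cor2}
In the setting of Theorem \ref{main}, $K_X$ is ample as soon as $N_x=0$ for one point $x$, or the topological Euler characteristic of $X$ is nonzero, or $\pi_1(X)$ is finite.
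\end{corollary}

Each of these conditions forces $T$ to be a point. The first one holds wherever the holomorphic sectional curvature is negative, so the corollary contains the theorem of Wan, and its predecessors for K\"ahler metrics \cite{DT, WY2}.

For K\"ahler metrics of nonpositive bisectional curvature, the splitting is due to Wu-Zheng \cite{WZ} and Liu \cite{Li}. For K\"ahler metrics of nonpositive holomorphic sectional curvature on projective manifolds, it was derived in \cite{HLWZ} from the abundance conjecture. The recent preprint \cite{O2} announces that a nef canonical class on a compact K\"ahler manifold is represented by a semiample $\mathbb{Q}$-line bundle. This would supply the hypothesis needed in \cite{HLWZ}, but it says nothing about the metric, and the arguments of \cite{HLWZ} need the metric to be K\"ahler. We use neither of these results. Instead we extract the flat factor from the twisted K\"ahler-Einstein metrics $\omega_\ve$ of \cite{WY, TY}: the tensors $\ve\omega_\ve^{-1}$ subconverge as $\ve\to0$, and the main point is that the limit is parallel.

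Tosatti-Yang \cite{TY} asked whether $K_X$ is still nef when $(X,h)$ is an arbitrary compact Hermitian manifold with nonpositive holomorphic sectional curvature. When the curvature is negative everywhere $X$ is hyperbolic, and this case is covered by the recent work on Kobayashi's conjecture \cite{O1, LSWZ, QT2}. We do not settle the general question. We do show that the answer is negative if compactness is weakened to completeness, even with bounds at infinity:

\begin{theorem}\label{ex}
There is a quasi-projective threefold $X$ with a complete Hermitian metric of negative holomorphic sectional curvature, whose torsion and curvature are bounded, and a compact curve $C\subset X$ with $K_X\cdot C=-2$.
\end{theorem}

\begin{remark}
Theorem \ref{main}, and even the semiampleness of $K_X$, fails for general compact complex manifolds. There is a $2$-dimensional torus $A$ with a diagonal automorphism $f=\mathrm{diag}(\lambda_1,\lambda_2)$ such that the quotient of $A\times\C$ by $(w,z)\sim(w,z+1)\sim(f(w),z+\sqrt{-1})$ has Kodaira dimension $-\infty$, see \cite{Ma} and \cite[Example 3.1]{To}. The metric $|dz|^2+\sum_j|\lambda_j|^{-2\mathrm{Im}\, z}|dw_j|^2$ descends to this quotient, and its curvature is zero.
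\end{remark}

\begin{remark}
If $X$ is projective, then a further finite \'etale cover is biholomorphic to a product. Let $X'$ be the cover in Theorem \ref{main}. The constant $1$-forms on $T$ descend to $X'$, so $T\to\mathrm{Alb}(X')$ has finite kernel, and Poincar\'e reducibility gives a $T$-equivariant map from $X'$ to a torus isogenous to $T$. A component $Y'$ of a fiber is \'etale over $Y$, and $T\times Y'\to X'$ is finite \'etale.
\end{remark}

\section{Proof of the main theorem}

In this section we prove Theorem \ref{main}, except for Proposition \ref{key}, whose proof is deferred to the next section. Let $n=\dim X$, and fix a K\"ahler form $\omega$ on $X$.

We will work with the connection $D$ on $T^{1,0}X$ whose $(0,1)$ part is $\ov{\de}$ and whose Christoffel symbols are
$$\Gamma^p_{ik}=\tfrac12 h^{p\ov{q}}(\de_ih_{k\ov{q}}+\de_kh_{i\ov{q}}).$$
It is torsion-free. It need not preserve $h$, but it satisfies
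\begin{equation}\label{skew}
D_ih_{k\ov{\ell}}+D_kh_{i\ov{\ell}}=0.
\end{equation}
Its curvature $F$ has no $(0,2)$ part. The $(1,1)$ part $F_{i\ov{j}k}{}^p=-\de_{\ov{j}}\Gamma^p_{ik}$ is the Chern curvature symmetrized in $i,k$. Lowering the last index with $h$, we therefore have
\begin{equation}\label{QF}
2Q_{i\ov{j}k\ov{\ell}}=F_{i\ov{j}k\ov{\ell}}+F_{i\ov{\ell}k\ov{j}}.
\end{equation}
Our hypothesis is that $Q(v,\ov{v},v,\ov{v})\leq0$ for all $v$.

The starting point is the following integrated Schwarz lemma, due to Qin-Tian \cite{QT} and, in this form, to Wan \cite[Section 3]{Wa}.

\begin{lemma}\label{schwarz}
Let $g$ be a K\"ahler metric on $X$, let $S^p_{ik}=\Gamma^p_{ik}-\Gamma(g)^p_{ik}$, and put
$$|S|^2=g^{i\ov{j}}g^{k\ov{\ell}}h_{p\ov{q}}S^p_{ik}\ov{S^q_{j\ell}},\qquad q=-g^{i\ov{j}}g^{k\ov{\ell}}Q_{i\ov{j}k\ov{\ell}}.$$
Then $|Q|_g\leq C_nq$, and
$$\int_X(|S|^2+q)\,\omega_g^n=-\int_Xg^{i\ov{\ell}}g^{k\ov{j}}h_{k\ov{\ell}}\Ric(g)_{i\ov{j}}\,\omega_g^n.$$
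\end{lemma}
\begin{proof}
Up to a dimensional constant, $q$ is the average of $|Q(v,\ov{v},v,\ov{v})|$ over the unit sphere of $g$. This average is a norm on the space of tensors with the symmetries of $Q$, which proves the first claim. If $\nabla$ is the connection of $g$, then $F_{i\ov{j}k}{}^p=R(g)_{i\ov{j}k}{}^p-\nabla_{\ov{j}}S^p_{ik}$, and so
$$-q=g^{i\ov{\ell}}g^{k\ov{j}}h_{k\ov{\ell}}\Ric(g)_{i\ov{j}}-g^{i\ov{j}}g^{k\ov{\ell}}h_{p\ov{\ell}}\nabla_{\ov{j}}S^p_{ik}.$$
We integrate the last term by parts. Since $S^p_{ik}$ is symmetric, only the part of $\nabla_{\ov{j}}h_{p\ov{\ell}}$ which is symmetric in $j,\ell$ contributes, and this part equals $h_{p\ov{q}}\ov{S^q_{j\ell}}$.
\end{proof}

We will also use the following algebraic fact twice.

\begin{lemma}\label{alg}
Let $V\subset T_x^{1,0}X$ be a subspace on which $Q$ vanishes, and let $b$ be a Hermitian inner product on $V$. Suppose that for all real vectors $\xi,\eta\in V\oplus\ov{V}$ the endomorphism $F(\xi,\eta)$ preserves $V$ and is skew-Hermitian for $b$. Then $F(\xi,\eta)|_V=0$ for all such $\xi,\eta$.
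\end{lemma}
\begin{proof}
On $V$ the $(2,0)$ part of $F$ is minus the adjoint of the $(0,2)$ part, so it is zero. Choose a $b$-orthonormal basis $e_i$ of $V$ in which $h$ is diagonal, with entries $\lambda_i>0$. The tensor $\rho_{i\ov{j}k\ov{\ell}}=b(F(e_i,\ov{e}_j)e_k,e_\ell)$ is symmetric in $i,k$ and satisfies $\ov{\rho_{i\ov{j}k\ov{\ell}}}=\rho_{j\ov{i}\ell\ov{k}}$, so it is also symmetric in $j,\ell$. Then \eqref{QF} reads $0=(\lambda_j+\lambda_\ell)\rho_{i\ov{j}k\ov{\ell}}$.
\end{proof}

By \cite[Theorem 1.1(1)]{Ta}, a compact K\"ahler manifold which has a Hermitian metric of nonpositive holomorphic sectional curvature contains no rational curve, and its canonical bundle is nef. So for $0<\ve\leq1$ the theorem of Aubin \cite{A} and Yau \cite{Ya} provides K\"ahler metrics
\begin{equation}\label{ma}
\omega_\ve=\ve\omega-\Ric(\omega)+\ddbar u_\ve,\qquad\omega_\ve^n=e^{u_\ve}\omega^n,
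\end{equation}
which satisfy $\Ric(\omega_\ve)=-\omega_\ve+\ve\omega$. Let $\nu$ be the numerical dimension of $K_X$, and $m=n-\nu$. The volume $\mathcal{V}(\ve)=\int_X\omega_\ve^n$ is a polynomial in $\ve$ whose lowest term is a positive multiple of $\ve^m$. We define
$$\mu_\ve=\omega_\ve^n/\mathcal{V}(\ve),\qquad B_\ve^{i\ov{j}}=\ve g_\ve^{i\ov{j}}.$$
For a Hermitian tensor $M^{i\ov{j}}$ and a $(1,1)$-form $\alpha$ we write $\langle M,\alpha\rangle=M^{i\ov{j}}\alpha_{i\ov{j}}$. When we speak of products, traces, inverses or images of such tensors, we use $h$ to view them as self-adjoint endomorphisms; thus $\tr M=\langle M,h\rangle$. Covariant derivatives are always taken with both indices up.

\begin{proposition}\label{key}
Along some sequence $\ve\to0$, the densities of $\mu_\ve$ converge almost everywhere to an almost everywhere positive function, and $B_\ve$ converges almost everywhere to a smooth tensor $B\geq0$ of rank $m$ with $DB=0$. The image $V$ of $B$ satisfies $V_x\subset N_x$ for all $x$.
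\end{proposition}

Granting this for the moment, we prove Theorem \ref{main} in three steps.

\smallskip
\noindent{\bf Step 1: the universal cover splits.} The subbundle $V$ is parallel, and so is the metric $b=h(B^{-1}\cdot,\cdot)$ on it. Hence $F$ acts on $V$ by skew-Hermitian endomorphisms, and its $(2,0)$ part vanishes there. If $v,z\in V$, $y\in V^\perp$ and $w$ is arbitrary, then \eqref{QF} gives
$$0=h(F(w,\ov{y})v,z)+h(F(w,\ov{z})v,y)=h(F(w,\ov{y})v,z).$$
So $F(w,\ov{y})|_V=0$ when $y\in V^\perp$, and by taking adjoints also when $w\in V^\perp$. Lemma \ref{alg} handles the case $w,y\in V$, and we conclude that $V$ is flat.

On the universal cover $\ti{X}$ we can thus find a parallel $b$-orthonormal frame $v_1,\dots,v_m$ of $V$. These vector fields are holomorphic and commute. They are complete, because $\sum|v_a|_h^2=\tr B$ is bounded. In local coordinates in which $v_a=\de_a$, the equation $Dv_a=0$ says that
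\begin{equation}\label{kill}
\de_ah_{i\ov{\ell}}=-\de_ih_{a\ov{\ell}}\quad\text{for all }i,\ell.
\end{equation}
Taking $i=a$ gives $\de_ah_{a\ov{\ell}}=0$. Using \eqref{kill} and its conjugate we get, with no summation,
$$\de_a\de_ah_{i\ov{\ell}}=0,\qquad\de_a\de_{\ov{a}}h_{i\ov{\ell}}=\de_i\de_{\ov{\ell}}h_{a\ov{a}}.$$
If $\Phi_\zeta$, $\zeta\in\C$, is the flow of $v_a$ and $w$ is a tangent vector, it follows that
$$|(\Phi_\zeta)_*w|^2_h=c_0+\mathrm{Re}(c_1\zeta)+c_2|\zeta|^2,\qquad c_2=w^i\ov{w^\ell}\de_i\de_{\ov{\ell}}|v_a|_h^2.$$
The left side is nonnegative, so $c_2\geq0$ and each $|v_a|^2_h$ is plurisubharmonic. Their sum is a function on $X$, hence constant. Therefore $c_2=0$, and then $c_1=0$ too. This shows that the flows are isometries, and that both sides of \eqref{kill} vanish.

Consequently the $1$-forms $\theta_a=h(\cdot,v_a)$ are holomorphic and the functions $h(v_a,v_b)$ are constant. After a constant change of frame, we may assume that the $v_a$ are $h$-orthonormal. The deck group $\Pi$ acts on them by constant unitary matrices, so $\sum\theta_a\wedge\ov{d\theta_a}$ descends to $X$. By Stokes' theorem $\int_X\sum d\theta_a\wedge\ov{d\theta_a}\wedge\omega^{n-2}=0$, and so $\theta_a=d\zeta^a$ for a holomorphic map $\zeta:\ti{X}\to\C^m$. Let $\ti{Y}=\zeta^{-1}(0)$. The flows of the $v_a$ now give a holomorphic isometry
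$$(\ti{X},h)\cong(\C^m\times\ti{Y},\ |d\zeta|^2+h_Y),$$
and each $\gamma\in\Pi$ has the form $(\zeta,y)\mapsto(U_\gamma\zeta+a_\gamma,\gamma_Y(y))$ with $U_\gamma\in U(m)$.

\smallskip
\noindent{\bf Step 2: the group $\Pi_Y=\{\gamma_Y\}$ is discrete.} The argument is modeled on those of Nadel \cite{Na} and Wu-Zheng \cite{WZ}. Let $\beta=\sqrt{-1}\sum d\zeta^a\wedge d\ov{\zeta^a}$ and $\chi=\ddbar\log\det h$. These are closed forms on $X$, and $\chi$ represents $2\pi c_1(K_X)$ and is pulled back from $\ti{Y}$.

Up to a constant, the ratio $\ve^m\beta^m\wedge\omega_\ve^\nu/\omega_\ve^n$ is the $m$-th elementary symmetric function of the eigenvalues of $B_\ve^{i\ov{j}}\beta_{k\ov{j}}$. By Proposition \ref{key} it has a positive limit almost everywhere. Integrating against $\mu_\ve$, and using Fatou's lemma and $\mathcal{V}(\ve)\geq c\ve^m$, we obtain
\begin{equation}\label{big}
\int_X(\chi+\beta)^n=\binom{n}{m}\int_X\beta^m\wedge\chi^\nu>0.
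\end{equation}
Let $\omega_h$ be the fundamental form of $h$, and solve
$$\eta_\ve=\chi+\beta+\ve\omega+\ddbar w_\ve>0,\qquad\eta_\ve^n=e^{w_\ve}\omega_h^n,$$
so that $\Ric(\eta_\ve)=-\eta_\ve+\beta+\ve\omega$. By \eqref{big} we have $\sup_Xw_\ve\geq-C$, and at a maximum point of $w_\ve$ we have $\chi+\beta+\ve\omega\geq\eta_\ve$. Letting $\ve\to0$ we find a point where $\chi+\beta>0$. Hence $\chi$ is positive definite on a nonempty open set $\Omega\subset\ti{Y}$.

Let $G$ be the closure of $\Pi_Y$ in the Lie group $I$ of holomorphic isometries of $\ti{Y}$. A theorem of Auslander \cite[Theorem 8.24]{Ra} says that if a discrete subgroup of a Lie group is projected to the quotient by a closed connected solvable normal subgroup, then the closure of its image has solvable identity component. We apply it to $\Pi\subset(\C^m\rtimes U(m))\times I$ and the normal subgroup $\C^m$. Since $U(m)$ is compact, we see that the Lie algebra of $G$ is solvable. Suppose that it is nonzero, and let $\mathfrak{a}$ be the last nonzero term of its derived series. This is an abelian algebra of Killing fields which is normalized by $\Pi$. Let $Z_1,\dots,Z_k$ be the $(1,0)$ parts of a basis of $\mathfrak{a}$. We claim that
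$$s=Z_1\wedge\dots\wedge Z_k\not\equiv0.$$

Choose $y\in\Omega$ where the rank of the evaluation map $\mathfrak{a}\to T_y\ti{Y}$ is largest. Suppose that $\xi\in\mathfrak{a}$ vanishes at $y$. Near $y$ we can write $\xi=\sum f_j\xi_j$ with $\xi_j\in\mathfrak{a}$ and $f_j(y)=0$. So the linearization of $\xi$ at $y$ takes values in $\mathfrak{a}(y)$, and it kills $\mathfrak{a}(y)$ because $\mathfrak{a}$ is abelian. Being nilpotent and skew-symmetric it is zero, and so $\xi=0$. Thus the $Z_i(y)$ are independent over $\mathbb{R}$.

The divergence $\mathrm{div}Z_i$ with respect to the volume form of $h_Y$ is purely imaginary and invariant under $\mathfrak{a}$, and $\ov{Z}_j(\mathrm{div}Z_i)=\chi_{p\ov{q}}Z_i^p\ov{Z_j^q}$. Hence
$$0=(Z_j+\ov{Z}_j)\,\mathrm{div}Z_i=2\sqrt{-1}\,\mathrm{Im}\big(\chi_{p\ov{q}}Z_i^p\ov{Z_j^q}\big).$$
The Gram matrix of the $Z_i(y)$ with respect to $\chi$ is therefore real, and so it is positive definite. This proves the claim.

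We regard $s$ as a holomorphic section of $\Lambda^kT^{1,0}\ti{X}$. The form $\beta$ vanishes on the span $E$ of the $Z_i$, so where $s\neq0$ the Bochner formula gives
$$\Delta_{\eta_\ve}\log|s|^2_{\eta_\ve}\geq-\tr_{\eta_\ve|_E}\big(\Ric(\eta_\ve)|_E\big)\geq k-\ve\tr_{\eta_\ve}\omega.$$
Since $\log|s|_{\eta_\ve}^2$ is quasi-plurisubharmonic, this holds everywhere in the sense of distributions. Deck transformations multiply $s$ by constants, so $\ov{\de}\log|s|_{\eta_\ve}^2$ descends to $X$, and Stokes' theorem yields
$$k\int_X\eta_\ve^n\leq n\ve\int_X\omega\wedge\eta_\ve^{n-1}.$$
As $\ve\to0$ this contradicts \eqref{big}. Hence $\Pi_Y$ is discrete, and it acts properly discontinuously on $\ti{Y}$.

\smallskip
\noindent{\bf Step 3: the finite cover.} By Step 2 the images in $X$ of the leaves $\C^m\times\{y\}$ are compact, and the kernel of $\Pi\to\Pi_Y$ acts on $\C^m$ properly discontinuously and cocompactly. By Bieberbach's theorem the translations in this kernel form a lattice $\Lambda$. It is normal in $\Pi$, so the matrices $U_\gamma$ preserve $\Lambda$ and form a finite group. Passing to a subgroup of finite index, we may assume that $U_\gamma=1$ for all $\gamma$.

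Then $\gamma\mapsto a_\gamma$ is a homomorphism onto a finitely generated subgroup of $\C^m$ containing $\Lambda$. Choose a subgroup $\Lambda'$ such that $\Lambda\oplus\Lambda'$ has finite index in this image, and let $\Pi'=\{\gamma:a_\gamma\in\Lambda'\}$. The group $\Lambda\times\Pi'$ has finite index in $\Pi$, and $\Pi'$ acts faithfully on $\ti{Y}$. If $\gamma\in\Pi'$ fixes a point of $\ti{Y}$, then it has finite order, so $a_\gamma=0$. It then fixes a point of $\ti{X}$, and so $\gamma=1$.

Therefore $Y=\ti{Y}/\Pi'$ is a compact manifold, and with $T=\C^m/\Lambda$ the manifold $X'=(T\times\ti{Y})/\Pi'$ is a finite \'etale cover of $X$. Let $p:X'\to Y$ be the projection. The fiber integral $p_*(\omega^{m+1})$ is a K\"ahler form on $Y$, and $h_Y$ has nonpositive holomorphic sectional curvature. So $K_Y$ is nef and $Y$ has no rational curves. By \eqref{big} we have $K_Y^\nu>0$. Hence $K_Y$ is big \cite{DP}, and $Y$ is projective by Moishezon's theorem. A projective manifold of general type without rational curves has ample canonical bundle (see \cite{Ka} and \cite{WY}), so $K_Y$ is ample.

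Finally $K_{X'}=p^*K_Y$, and semiampleness and the Kodaira dimension are unchanged by finite \'etale covers. This proves Theorem \ref{main}.

\section{Proof of Proposition \ref{key}}

Throughout this section $C$ is independent of $\ve$, and we pass to subsequences without further mention. Let $S_\ve,q_\ve$ be the quantities of Lemma \ref{schwarz} for $\omega_\ve$. Since $\Ric(\omega_\ve)=-\omega_\ve+\ve\omega$, that lemma gives
\begin{equation}\label{delta}
\delta_\ve:=\ve\int_X(|S_\ve|^2+q_\ve)\,d\mu_\ve=\int_X\big(\tr B_\ve-\langle B_\ve^2,\omega\rangle\big)\,d\mu_\ve.
\end{equation}
As $\delta_\ve\geq0$ and $\langle B_\ve^2,\omega\rangle\geq C^{-1}(\tr B_\ve)^2$, it follows that
\begin{equation}\label{L2}
\int_X(\tr B_\ve)^2d\mu_\ve\leq C,\qquad\delta_\ve\leq C.
\end{equation}
For cohomological reasons we also have
\begin{equation}\label{coh}
\int_X\langle B_\ve,\omega\rangle\,d\mu_\ve=\frac{\ve\mathcal{V}'(\ve)}{\mathcal{V}(\ve)}\to m,\qquad\int_X(\tr_\omega\omega_\ve)\,\omega^n\leq C.
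\end{equation}
The bound $\delta_\ve\leq C$ is enough to produce a measurable limit $B$. We will use this limit to show that in fact $\delta_\ve\to0$, and deduce from this that $B$ is parallel.

\smallskip
\noindent{\bf Step 1: convergence.} Write $\mu_\ve=e^{\vp_\ve}\omega^n$. Then $\ddbar\vp_\ve\geq-C\omega$ and $\int_Xe^{\vp_\ve}\omega^n=1$, so Green's formula and Jensen's inequality show that $\vp_\ve\leq C$ and that $\vp_\ve$ is bounded in $W^{1,1}$. (Compactness of the potentials plays a similar role in \cite{DT, WY2}.) We may assume that $\vp_\ve\to\vp$ in $L^1$ and almost everywhere, and we let $\mu=e^\vp\omega^n$. This is a probability measure with the same null sets as $\omega^n$.

If $e_1,\dots,e_n$ is a unitary basis for $\omega_\ve/\ve$, then $B_\ve=\sum e_a\otimes\ov{e}_a$. Since $B_\ve$ is parallel for $\omega_\ve$, we have $D_\xi B_\ve=\sum S_\ve(\xi,e_a)\otimes\ov{e}_a$ for $\xi\in T^{1,0}X$. Therefore
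$$|DB_\ve|\leq C(\ve|S_\ve|^2)^{1/2}(\tr_\omega\omega_\ve)^{1/2}(\tr B_\ve)^{1/2}.$$
By Cauchy-Schwarz, \eqref{delta} and \eqref{coh}, the bounded tensors $P_\ve=B_\ve/(1+\tr B_\ve)$ then satisfy
\begin{equation}\label{DP}
DP_\ve=-\langle P_\ve,Dh\rangle P_\ve+E_\ve,\qquad\int_X|E_\ve|e^{\vp_\ve}\omega^n\leq C\delta_\ve^{1/2}.
\end{equation}
So $e^{\vp_\ve}P_\ve$ is bounded in $W^{1,1}$, and we may assume that $P_\ve\to P$ almost everywhere. By \eqref{L2} and Fatou's lemma, $\tr P<1$ almost everywhere. Hence $B_\ve\to B:=P/(1-\tr P)$ almost everywhere, and $B\in L^2(\mu)$. Moreover $e^{\vp_\ve}B_\ve\to e^\vp B$ in $L^1$, because this sequence is bounded in $L^2$.

For every smooth function $f$ we have $\int_X\langle B_\ve,\ddbar f\rangle d\mu_\ve=0$. By \eqref{ma} it follows that $\int_X\langle B_\ve,\Ric(\omega)\rangle d\mu_\ve=O(\ve)$. In the limit we get
\begin{equation}\label{lim}
\int_X\langle B,\ddbar f\rangle d\mu=0,\quad\int_X\langle B,\Ric(\omega)\rangle d\mu=0,\quad\int_X\langle B,\omega\rangle d\mu=m.
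\end{equation}

Let $V_x$ be the image of $B(x)$. Applying $B_\ve^{1/2}$ to a fixed $h$-unitary basis gives a unitary basis $e^\ve_a$ for $\omega_\ve/\ve$, and at almost every point these vectors converge to vectors which span $V_x$. By Lemma \ref{schwarz}, the components of $Q$ in this basis are at most $C\ve^2q_\ve$, which tends to zero in measure by \eqref{delta} and \eqref{L2}. So $Q$ vanishes on $V_x$ for almost every $x$.

\smallskip
\noindent{\bf Step 2: a consequence of nefness.} Let us call a measurable Hermitian tensor $M$ \emph{admissible} if $0\leq M\leq AB$ for some constant $A$, and $\int_X\langle M,\ddbar f\rangle d\mu=0$ for all smooth $f$. Writing $B^{-1}$ for the inverse of $B$ on $V$, we claim that every admissible $M$ satisfies
\begin{equation}\label{adm}
\int_X\langle M,\omega\rangle\,d\mu\geq\int_X\tr(MB^{-1})\,d\mu.
\end{equation}
Indeed, by \eqref{ma} we have
$$0\leq\int_X\langle M,\omega_\ve\rangle d\mu=\ve\int_X\langle M,\omega\rangle d\mu-\int_X\langle M,\Ric(\omega)\rangle d\mu,$$
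so $\int_X\langle M,\Ric(\omega)\rangle d\mu\leq0$. The same applies to $AB-M$, and then \eqref{lim} shows that this integral is zero. Dividing by $\ve$, we see that
$$\int_X\langle M,\omega\rangle d\mu=\int_X\tr(MB_\ve^{-1})\,d\mu\quad\text{for every }\ve.$$
At almost every $x$, for all $v\in V_x$ we have
$$h(B_\ve^{-1}v,v)\geq2h(B^{-1}v,v)-h(B_\ve B^{-1}v,B^{-1}v)\longrightarrow h(B^{-1}v,v),$$
and \eqref{adm} follows from Fatou's lemma.

\smallskip
\noindent{\bf Step 3: $\psi(\tr B)B^2$ is admissible for every $0\leq\psi\in C^\infty_c(\mathbb{R})$.} Since $B^2\leq(\tr B)B$, only the condition on $\ddbar f$ needs proof. We have very little regularity for $B$, so we work on the total space $\mathcal{E}$ of $(T^{1,0}X)^{\oplus n}$, where all the relevant objects are smooth. Its points are $n$-tuples $e=(e_1,\dots,e_n)$, and it carries the complex vector fields
$$Z_a=e_a^i\Big(\frac{\de}{\de z^i}-\sum_b\Gamma^p_{ik}e_b^k\frac{\de}{\de e_b^p}\Big),$$
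which are the $D$-horizontal lifts of the $e_a$. For $\lambda\in\C^n$ let $W_\lambda=\sum(\lambda^aZ_a+\ov{\lambda^a}\,\ov{Z}_a)$. Since $D$ is torsion-free, $[W_\lambda,W_{\lambda'}]$ is the vertical vector field with components $-F(\xi,\eta)e_b$, where $\xi=2\mathrm{Re}\sum\lambda^ae_a$ and $\eta=2\mathrm{Re}\sum\lambda'^ae_a$.

The set $O_x=\{e\in\mathcal{E}_x:\sum e_a\otimes\ov{e}_a=B(x)\}$ is a single orbit of $U(n)$. Let $\sigma$ be the probability measure on $\mathcal{E}$ obtained by integrating the invariant probability measures of these orbits against $\mu$. Define $\sigma_\ve$ in the same way from $B_\ve$ and $\mu_\ve$, so that $\sigma_\ve\to\sigma$ weakly by Step 1.

Now $\sigma_\ve$ is the Liouville measure of the unitary frame bundle of $\omega_\ve/\ve$. It is therefore invariant under the analogs of the $W_\lambda$ for the Levi-Civita connection of $\omega_\ve$. On this frame bundle the difference between $Z_a$ and its analog has components $-S_\ve(e_a,e_b)$, of length at most $\ve|S_\ve|$. Since $\int_X\ve^2|S_\ve|^2d\mu_\ve\leq C\ve$, in the limit we obtain
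\begin{equation}\label{inv}
\int_{\mathcal{E}}Z_a\Psi\,d\sigma=\int_{\mathcal{E}}\ov{Z}_a\Psi\,d\sigma=0\quad\text{for all }\Psi\in C_c^\infty(\mathcal{E}).
\end{equation}

The same identity then holds for the vertical field $W=[W_\lambda,W_{\lambda'}]$. We multiply $\Psi$ by functions on $X$, and let $\Psi$ range over a countable $C^1$-dense set. This shows that for almost every $x$ the integral of $W\Psi$ over $O_x$ vanishes for all $\Psi\in C_c^\infty(\mathcal{E}_x)$. Take for $\Psi$ a component of $\sum e_a\otimes\ov{e}_a-B(x)$ times an arbitrary test function. We find that $W(\sum e_a\otimes\ov{e}_a)=0$ on $O_x$, which means that
$$F(\xi,\eta)B+BF(\xi,\eta)^*=0\quad\text{for all real }\xi,\eta\in V_x\oplus\ov{V}_x.$$
Thus $F(\xi,\eta)$ preserves $V_x$ and is skew-Hermitian for $h(B^{-1}\cdot,\cdot)$. By Step 1 and Lemma \ref{alg} it vanishes on $V_x$. In other words, all commutators of the fields $Z_a,\ov{Z}_b$ vanish $\sigma$-almost everywhere.

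If a smooth function vanishes $\sigma$-almost everywhere, then by \eqref{inv} so do its derivatives along $Z_a$ and $\ov{Z}_a$. So on the support of $\sigma$, iterated derivatives along these fields do not depend on their order. We apply this to the functions $H_{ab}=h(e_a,e_b)$. By \eqref{skew}, $Z_cH_{ab}$ is skew-symmetric in $c,a$. Hence on the support of $\sigma$ the expression $Z_dZ_cH_{ab}$ is symmetric in $d,c$ and skew-symmetric in $c,a$, which forces it to be zero. By conjugation $\ov{Z}_d\ov{Z}_cH_{ab}=0$ there as well, and so all third derivatives of $H_{ab}$ along our fields vanish on the support of $\sigma$.

The flow of $W_\lambda$ is parallel transport along geodesics of $D$. These have constant $h$-speed by \eqref{skew}, so the flow is complete, and by \eqref{inv} it preserves $\sigma$. Along each orbit in the support of $\sigma$, the function $H_{ab}$ is a polynomial in time. By Poincar\'e recurrence almost all of these polynomials are constant. We conclude that
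\begin{equation}\label{const}
Z_cH_{ab}=\ov{Z}_cH_{ab}=0\quad\sigma\text{-almost everywhere}.
\end{equation}
On $O_x$ we have $\tr B=\sum H_{cc}$ and $B^2=\sum H_{ba}e_a\otimes\ov{e}_b$, while $\ov{Z}_bZ_af=e_a^i\ov{e_b^j}\de_i\de_{\ov{j}}f$. Therefore, by \eqref{inv} and \eqref{const},
$$\int_X\psi(\tr B)\langle B^2,\ddbar f\rangle\,d\mu=\sum_{a,b}\int_{\mathcal{E}}\psi\Big(\sum_cH_{cc}\Big)H_{ba}\,\ov{Z}_bZ_af\,d\sigma=0.$$

\smallskip
\noindent{\bf Step 4: the limit is parallel.} We apply \eqref{adm} to $M=\psi(\tr B)B^2$ and let $\psi$ increase to $1$. This gives $\int_X\langle B^2,\omega\rangle d\mu\geq\int_X\tr B\,d\mu$. On the other hand, \eqref{delta}, Step 1 and Fatou's lemma give
$$0\leq\limsup_{\ve\to0}\delta_\ve\leq\int_X\tr B\,d\mu-\int_X\langle B^2,\omega\rangle\,d\mu.$$
Hence
\begin{equation}\label{eq}
\delta_\ve\to0,\qquad\int_X\langle B^2,\omega\rangle\,d\mu=\int_X\tr B\,d\mu.
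\end{equation}

Let $\vartheta_j:\mathbb{R}\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-2j]$ and to $1$ on $[-j,\infty)$, with $|\vartheta_j'|\leq2/j$. By \eqref{DP} and the $W^{1,1}$ bound for $\vp_\ve$,
$$\big\|D(\vartheta_j(\vp_\ve)P_\ve)+\vartheta_j(\vp_\ve)\langle P_\ve,Dh\rangle P_\ve\big\|_{L^1}\leq Ce^{2j}\delta_\ve^{1/2}+C/j.$$
Letting $\ve\to0$ and then $j\to\infty$, we see that $DP=-\langle P,Dh\rangle P$ in the sense of distributions. As $P$ is bounded, it is Lipschitz, and then smooth by iteration. The function $1-\tr P$ solves the linear equation $d(1-\tr P)=-(1-\tr P)\langle P,Dh\rangle$ and is not identically zero, so it never vanishes. Therefore $B=P/(1-\tr P)$ is smooth, and $DB=0$.

In particular $B$ has constant rank $r$. Taking $M=B$ in \eqref{adm} gives $m\geq r$. For small $c>0$ the tensor $B^2-cB$ is also admissible, so
$$\int_X\langle B^2,\omega\rangle\,d\mu-cm\geq\int_X\tr B\,d\mu-cr,$$
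and \eqref{eq} gives $m\leq r$.

It remains to show that $V_x\subset N_x$. With $e_a^\ve$ as in Step 1, Lemma \ref{schwarz} gives
$$|Q(e^\ve_a,\ov{e}^\ve_b,w,\ov{w})|\leq C\ve q_\ve(\tr_\omega\omega_\ve)|w|_h^2.$$
Here $\ve q_\ve\to0$ in measure by \eqref{eq}, and $\tr_\omega\omega_\ve$ is bounded in $L^1$, so their product tends to zero in measure. Hence $Q(v,\ov{v},\cdot,\cdot)=0$ for $v\in V_x$, for almost every $x$ and then for all $x$ by continuity. We finish as in \cite[Section 2]{HLWZ}. For $v\in V_x$, $w\in T_x^{1,0}X$ and $t\in\C$, evaluating $Q$ on $w+tv$ gives
$$Q(w,\ov{w},w,\ov{w})+4\mathrm{Re}\big(tQ(v,\ov{w},w,\ov{w})\big)+2\mathrm{Re}\big(t^2Q(v,\ov{w},v,\ov{w})\big)\leq0.$$
A harmonic function of $t$ which is bounded above is constant, so $Q(v,\ov{w},w,\ov{w})=0$. By polarization $v\in N_x$, and Proposition \ref{key} is proved.

\section{A complete counterexample}

In this section we prove Theorem \ref{ex}. Let $C$ be a compact Riemann surface of genus $6$, with the metric $\rho$ satisfying $\Ric(\rho)=-\rho$. Let $L$ be a line bundle of degree $6$ on $C$. Since $\deg K_C=10$, it has a Hermitian metric with curvature form $c\rho$, where $c=3/5$. On the total space of $L$ let $w$ be the tautological section, $\nabla$ the Chern connection, and $u=|w|^2$. We consider the Hermitian metric
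$$h_0=a\rho+|\nabla w|^2,\qquad a=2(1+u)^p,\quad p=8/5.$$

Take a holomorphic disc $t\mapsto(z(t),w(t))$ in $L$ with $z'\neq0$. Write $\de=\de/\de t$ and $\Delta=\de\ov{\de}$, and put
$$r=\rho(z)|z'|^2,\qquad\eta=\nabla_tw,\qquad E=ar+|\eta|^2.$$
Thus $E$ is the squared length of the velocity. We have
$$\Delta\log r=r,\quad\ov{\de}\eta=-crw,\quad\de u=\langle\eta,w\rangle,\quad\Delta u=|\eta|^2-cru,$$
and from these we compute
\begin{align*}
\Delta\log(1+u)&=\frac{|\eta|^2}{(1+u)^2}-\frac{cru}{1+u},\\
\de|\eta|^2&=\langle\nabla_t\eta,\eta\rangle-cr\langle\eta,w\rangle,\\
\Delta|\eta|^2&=|\nabla_t\eta|^2+c^2r^2u-3cr|\eta|^2-2cr\,\mathrm{Re}\big((\de\log r)\langle w,\eta\rangle\big).
\end{align*}
Set $\alpha=\de\log(ar)-c\langle\eta,w\rangle/a$. Then $\de E=ar\alpha+\langle\nabla_t\eta,\eta\rangle$, so that $|\de E|^2\leq E(ar|\alpha|^2+|\nabla_t\eta|^2)$. Substituting $\de\log r=\de\log(ar)-p\langle\eta,w\rangle/(1+u)$ and completing the square, we find
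\begin{align*}
\Delta E={}&ar|\alpha|^2+|\nabla_t\eta|^2+r^2\Big[a\Big(1-\frac{pcu}{1+u}\Big)+c^2u\Big]\\
&+r|\eta|^2\Big[(2p-3)c+\frac{pa}{(1+u)^2}-\frac{c^2u}{a}-\frac{2pc}{1+u}\Big].
\end{align*}
Since $pc=24/25$, the first bracket is at least $a/25$. The second one is at least
$$\frac{3}{25}+\Big(\frac{16}{5}-\frac{9}{50}-\frac{48}{25}\Big)(1+u)^{-2/5}\geq\frac{3}{25}.$$
Therefore $\Delta\log E\geq r/25$. For the conformal metric $h_1=(1+u)^{1/30}h_0$ this gives
$$\Delta\log\big((1+u)^{1/30}E\big)\geq\frac{r}{50}+\frac{|\eta|^2}{30(1+u)^2}\geq\frac{E}{100(1+u)^2}.$$
The holomorphic sectional curvature in a given direction is the largest curvature of a holomorphic disc tangent to it. So the holomorphic sectional curvature of $h_1$ is bounded above by a negative continuous function of $u$. This holds for the directions with $z'\neq0$, and hence for all directions by continuity.

Now let $X$ be the total space of $L\oplus L$. It is a closed complex submanifold of the product of two copies of $(L,h_1)$, so the induced metric $h$ has negative holomorphic sectional curvature. It is complete, since $h\geq\rho+|\nabla w_1|^2+|\nabla w_2|^2$.

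Using local unitary frames of $K_C$ and $L$ over finitely many discs in $C$, we get a unitary coframe for $h$ of the form
$$\theta^0=f\sqrt{\rho}\,dz,\qquad\theta^j=(1+u_j)^{1/60}\nabla w_j,\qquad f^2=2\sum_{j=1}^2(1+u_j)^{49/30}.$$
The structure functions of this coframe are sums of products of smooth functions on the discs with $1/f$, $w_j(1+u_j)^{1/60}/f^2$, and the derivatives of $\log f$ and $\log(1+u_j)$ along the dual frame, together with their conjugates. These functions and their first derivatives along the dual frame are bounded. Hence $h$ has bounded torsion and curvature.

Finally, the adjunction formula for the zero section $C\subset X$ gives
$$K_X\cdot C=\deg K_C-2\deg L=-2,$$
which proves Theorem \ref{ex}.

\begin{thebibliography}{99}
\bibitem{A} T. Aubin, {\em \'Equations du type Monge-Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. {\bf 102} (1978), 63--95.
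\bibitem{CH} J. Cao, A. H\"oring, {\em Rational curves on compact K\"ahler manifolds}, J. Differential Geom. {\bf 114} (2020), 1--39.
\bibitem{DP} J.-P. Demailly, M. P\u{a}un, {\em Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. {\bf 159} (2004), 1247--1274.
\bibitem{DT} S. Diverio, S. Trapani, {\em Quasi-negative holomorphic sectional curvature and positivity of the canonical bundle}, J. Differential Geom. {\bf 111} (2019), 303--314.
\bibitem{HLWZ} G. Heier, S.S.Y. Lu, B. Wong, F. Zheng, {\em Reduction of manifolds with semi-negative holomorphic sectional curvature}, Math. Ann. {\bf 372} (2018), 951--962.
\bibitem{Ka} Y. Kawamata, {\em On the length of an extremal rational curve}, Invent. Math. {\bf 105} (1991), 609--611.
\bibitem{LSWZ} Y. Li, H. Sun, Z. Wang, X. Zhou, {\em Disc functionals and rational curves}, arXiv:2611.30833.
\bibitem{Li} G. Liu, {\em Compact K\"ahler manifolds with nonpositive bisectional curvature}, Geom. Funct. Anal. {\bf 24} (2014), 1591--1607.
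\bibitem{Ma} G. Magn\'usson, {\em Automorphisms and examples of compact non-K\"ahler manifolds}, arXiv:1204.3165.
\bibitem{Na} A.M. Nadel, {\em Semisimplicity of the group of biholomorphisms of the universal covering of a compact complex manifold with ample canonical bundle}, Ann. of Math. {\bf 132} (1990), 193--211.
\bibitem{O1} OpenAI, {\em Canonical ampleness of compact hyperbolic K\"ahler manifolds}, preprint, September 2026, github.com/openai/math.
\bibitem{O2} OpenAI, {\em Numerical semiampleness of nef adjoint classes on compact K\"ahler manifolds}, preprint, October 2026, github.com/openai/math.
\bibitem{Ou} W. Ou, {\em A characterization of uniruled compact K\"ahler manifolds}, arXiv:2501.18088.
\bibitem{QT} X. Qin, Y. Tian, {\em Chern holomorphic sectional curvature: canonical ampleness, rigidity, and flatness counterexamples}, arXiv:2609.25762.
\bibitem{QT2} X. Qin, Y. Tian, {\em Hyperbolicity, canonical ampleness, and compact complex spaces of general type}, arXiv:2611.41453.
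\bibitem{Ra} M.S. Raghunathan, {\em Discrete subgroups of Lie groups}, Springer, 1972.
\bibitem{Ta} K. Tang, {\em Hermitian manifolds with nonpositive holomorphic sectional curvature}, arXiv:2607.23246.
\bibitem{To} V. Tosatti, {\em Non-K\"ahler Calabi-Yau manifolds}, arXiv:1401.4797.
\bibitem{TY} V. Tosatti, X. Yang, {\em An extension of a theorem of Wu-Yau}, J. Differential Geom. {\bf 107} (2017), 573--579.
\bibitem{Wa} X. Wan, {\em Positivity of the canonical bundle and Hermitian metrics with quasi-negative holomorphic sectional curvature}, arXiv:2610.08111.
\bibitem{WY} D. Wu, S.-T. Yau, {\em Negative holomorphic curvature and positive canonical bundle}, Invent. Math. {\bf 204} (2016), 595--604.
\bibitem{WY2} D. Wu, S.-T. Yau, {\em A remark on our paper ``Negative holomorphic curvature and positive canonical bundle''}, Comm. Anal. Geom. {\bf 24} (2016), 901--912.
\bibitem{WZ} H. Wu, F. Zheng, {\em Compact K\"ahler manifolds with nonpositive bisectional curvature}, J. Differential Geom. {\bf 61} (2002), 263--287.
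\bibitem{Ya} S.-T. Yau, {\em On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. {\bf 31} (1978), 339--411.
\end{thebibliography}

\end{document}
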